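\documentclass[10pt,a4paper]{article}
\usepackage[a4paper,inner=90pt,outer=90pt,textheight=640pt,centering]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathpartir}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\der}{\vdash}
\newcommand{\II}{\mathbb{I}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\NN}{\mathsf{N}}
\newcommand{\U}{\mathsf{U}}
\newcommand{\UU}{\mathtt{U}}
\newcommand{\Sp}{\mathsf{S}}
\newcommand{\Id}{\mathsf{Id}}
\newcommand{\Path}{\mathsf{Path}}
\newcommand{\Equiv}{\mathsf{Equiv}}
\newcommand{\ident}{\mathsf{id}}
\newcommand{\comp}{\mathsf{comp}}
\newcommand{\hcomp}{\mathsf{hcomp}}
\newcommand{\Fill}{\mathsf{fill}}
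\newcommand{\transp}{\mathsf{transp}}
\newcommand{\eq}{\mathsf{equiv}}
\newcommand{\Glue}{\mathsf{Glue}}
\newcommand{\glue}{\mathsf{glue}}
\newcommand{\ugl}{\mathsf{unglue}}
\newcommand{\base}{\mathsf{base}}
\newcommand{\LOOP}{\mathsf{loop}}
\newcommand{\ext}{\mathsf{ext}}
\newcommand{\sq}{\mathsf{sq}}
\newcommand{\con}{\mathsf{con}}
\newcommand{\yo}{\mathbf{y}}
\newcommand{\pabs}[1]{\langle #1\rangle\,}
\newcommand{\cd}[1]{\ulcorner #1\urcorner}
\newcommand{\dv}{\mathbin{\backslash}}

\begin{document}

\title{Regular Cubical Type Theory: a constructive model\\
in which path types are identity types}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a model of cubical type theory in which composition along a
constant open box is the identity. Path types then satisfy all rules of
Martin-L\"of's identity type, including its judgmental computation rule. The
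construction uses neither excluded middle nor choice. It is predicative for
one univalent universe containing the spheres, and it gives a cumulative
hierarchy of univalent universes in intuitionistic set theory with Grothendieck
universes. The model validates the equations of Cohen, Coquand, Huber and
M\"ortberg for these types, except for the one that defines composition in the
universe by glueing. We prove that this exception is unavoidable.
\end{abstract}

\tableofcontents

\section{Introduction}

Cohen, Coquand, Huber and M\"ortberg~\cite{CCHM} justify the univalence axiom
constructively, by interpreting a cubical type theory in cubical sets. Equality
in their theory is expressed by path types, and path induction is derived from
a composition operation. The computation rule for path induction holds only up
to a path. The identity type therefore has to be added as a separate type, and
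the last open problem in~\cite{CCHM} asks for a model where the two types are
the same.

The missing equation is \emph{regularity}: composition along a constant open
box returns the base of the box. It was part of a first version of the model,
and was given up after Licata found a problem with the universe (see the
acknowledgements of~\cite{CCHM}). With excluded middle one can test whether a
box is constant. Without it, Swan~\cite{Swan} showed that path types cannot be
identity types in a large class of presheaf models. To our knowledge, no
constructive model has combined regularity with a univalent universe of higher
types.

Our first result, Theorem~\ref{thm:main}, is such a model. It rests on two
constructions. One is a collection of small sets in which a bijection given
under an \emph{undecidable} condition can be turned into an equality. The other
is a \emph{division} of paths, satisfying the law $p^{-1}p=1$ strictly, with
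which glueing along an identity map can be made to leave composition unchanged.
Together they give a regular composition for the universe. For one universe,
which is the setting of~\cite{CCHM}, the argument is predicative. For a hierarchy
we also assume that truth values are small, as they are for Grothendieck
universes in intuitionistic set theory.

Our second result, Theorem~\ref{thm:collapse}, concerns the one equation
of~\cite{CCHM} that we give up. Together with regularity, this equation forces
every type in the universe to be a $1$-type. It is thus inconsistent with the
spheres.

\medskip

Section~\ref{sec:syntax} gives the type system and states both results.
Section~\ref{sec:sets} constructs the small sets, and
Sections~\ref{sec:semantics} to~\ref{sec:universe} build the model from them.
Section~\ref{sec:spheres} adds the spheres. The computation that proves the
second result is in Appendix~\ref{app:collapse}.

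\section{Regularity}\label{sec:syntax}

In this section we fix the type theory and the meta-theory, and state what will
be proved.

\subsection{Syntax and inference rules}

By \emph{cubical type theory} we mean the system of
\cite[Sections~2--7]{CCHM}, with the spheres $\Sp^k$ of
\cite[Section~9.2]{CCHM} as elements of the universe. We keep the notation of
that paper. The system has dependent products and sums, natural numbers, path
types, systems, glueing, a universe $\U$, and the operation
\begin{mathpar}
\inferrule{\Gamma\der\varphi:\FF\\ \Gamma,i:\II\der A\\
 \Gamma,\varphi,i:\II\der u:A\\
 \Gamma\der a:A(i0)[\varphi\mapsto u(i0)]}
 {\Gamma\der\comp^i~A~[\varphi\mapsto u]~a:A(i1)[\varphi\mapsto u(i1)]}
\end{mathpar}
with a defining equation for each type former. For the universe the equation is
\begin{equation}\label{eq:U}
\comp^i~\U~[\varphi\mapsto E]~A
 =\Glue~[\varphi\mapsto(E(i1),\eq^i~E(i/1-i))]~A,
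\end{equation}
where $\eq^i$ makes transport along a line of types into an equivalence.

\emph{Regular cubical type theory} is obtained by removing~\eqref{eq:U} and
adding, for a fresh name $i$, the \emph{regularity} rule
\begin{mathpar}
\inferrule{\Gamma\der\varphi:\FF\\ \Gamma\der A\\ \Gamma\der a:A}
 {\Gamma\der\comp^i~A~[\varphi\mapsto a]~a=a:A}
\end{mathpar}
The universe keeps its composition operation, and regularity applies to it. The
composition equations for all other types, including $\Glue$, are unchanged.

Path induction is defined as usual. Given a type $C$ depending on $x:A$ and
$\alpha:\Path~A~a~x$, and given $d:C(a,1_a)$ and $p:\Path~A~a~b$, we put
\[
\mathsf{J}~d~p=\transp^i~C(p~i,\pabs{j}p~(i\wedge j))~d.
\]
If $p=1_a$, the line of types does not depend on $i$. Regularity then gives the
judgmental equality $\mathsf{J}~d~1_a=d$, so we can take $\Id$ to be $\Path$.

\subsection{The results}

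We work in constructive set theory CZF~\cite{AR}. A \emph{set universe} is a
transitive set $V$ with $\mathbb{N}\in V$ which is closed under pairs, unions,
bounded separation and function sets, and which satisfies \emph{collection}: if
$a\in V$ and $\forall x\in a\,\exists y\in V\,R(x,y)$, then some $b\in V$
satisfies
\[
\forall x\in a\,\exists y\in b\,R(x,y)\qquad\text{and}\qquad
\forall y\in b\,\exists x\in a\,R(x,y).
\]
A \emph{truth value} is a subset $p$ of $1=\{\emptyset\}$, and it \emph{holds} if
$\emptyset\in p$. For set universes $V_0\in V_1\in\cdots$ we consider the
condition
\begin{equation}\tag{Res}\label{res}
\text{every truth value in some $V_n$ belongs to $V_0$.}
\end{equation}
It holds if $V_0$ contains the power set of $1$. In particular it holds for
Grothendieck universes in intuitionistic set theory IZF.

A \emph{model} is a category with families with operations for all the rules,
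which commute with substitution and satisfy all the judgmental equalities.
Universes are taken \`a la Tarski, with a decoding that commutes strictly with
the type formers. We leave the decoding implicit.

\begin{theorem}\label{thm:main}
The following hold in CZF.
\begin{enumerate}
\item Given set universes $V_0\in V_1\in V_2$, regular cubical type theory has a
model in cubical sets. Its universe is univalent and contains the spheres.
\item Given an infinite sequence of set universes satisfying~\eqref{res}, it
has such a model with a cumulative hierarchy $\U_1:\U_2:\cdots$ of univalent
universes.
\end{enumerate}
In both models, paths are functions on $\II$ with given endpoints, $\Id$ is
$\Path$, and $\NN$ is the constant presheaf of natural numbers.
\end{theorem}

\begin{theorem}\label{thm:collapse}
Regular cubical type theory with equation~\eqref{eq:U} proves, without using
the spheres, that every $X:\U$ is a $1$-type. With the spheres it is
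inconsistent.
\end{theorem}

\section{Small sets and realignment}\label{sec:sets}

This section solves the following problem. We are given a set $B$, a truth
value $p$ and, if $p$ holds, a bijection of $B$ with a set $A$. We want a copy of
$B$ that is \emph{equal} to $A$ if $p$ holds.

For arbitrary $A$ this implies excluded middle (compare~\cite{Swan}). Take
$p=q\vee\neg q$ and $A=\{\emptyset\}$, and let $B$ consist of two elements that
are equal exactly when $p$ holds. A set that is empty whenever $p$ holds is
empty, so both elements of the copy are $\emptyset$, and $p$ follows. We will
avoid such sets $A$. Every element that we use will have room for data that
disappears when $p$ holds.

\subsection{Flagged sets}

A statement is \emph{$n$-small} if it has a truth value in $V_n$. By collection,
these statements are closed under the connectives and under quantification over
elements of $V_n$.

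Let $V=\bigcup_nV_n$. The \emph{flag} of $x\in V$ is the truth value
$|x|=x\cap1$, and the \emph{children} of $x$ are the sets $y$ with $\{y\}\in x$.
We define $x\approx x'$, by recursion on $x$, to mean that $|x|=|x'|$ and that at
least one of the following is true:
\begin{itemize}
\item $|x|$ holds;
\item every child of $x$ is related to a child of $x'$, and for every child of
$x'$ some child of $x$ is related to it.
\end{itemize}
This is the equality of sets as trees~\cite{Aczel}, except that a node forgets
its children when its flag holds. By induction, $\approx$ is an equivalence
relation, and it is $n$-small on $V_n$.

Let $W=V/{\approx}$, and let $W_n\subseteq W$ be the image of $V_n$. A subset of
$W$ is \emph{$n$-small} if it has the form $\{[x]\mid x\in a\}$ for some
$a\in V_n$. For such a subset $X$ and a truth value $p\in V_n$, put
\[
\cd{p;X}=\bigl[\,p\cup\{\{x\}\mid x\in a\}\,\bigr]\in W_n,
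\qquad \cd{X}=\cd{\emptyset;X}.
\]
The representative has flag $p$ and set of children $a$. So $\cd{p;X}$ depends
neither on $a$ nor on $n$, and
\begin{equation}\label{eq:flag}
\cd{p;X}=\cd{q;Y}\quad\text{if, and only if,}\quad
p=q\text{ and }(p\text{ holds or }X=Y).
\end{equation}
In particular $X\mapsto\cd{X}$ is injective.

By collection, the image of an element of $V_n$ under a function into $W_n$ is
$n$-small. Hence so is the image of an $n$-small subset. Collection also shows
that a union of $n$-small subsets is $n$-small if it is indexed by an element of
$V_n$ or by an $n$-small subset. Finally, $n$-small subsets are closed under
separation by $n$-small statements.

\begin{definition}
An \emph{$n$-coded set} is a set $B$ with an injection $c:B\to W$ whose image is
$n$-small. We call $c(b)$ the \emph{code} of $b$.
\end{definition}

An $n$-coded set is in bijection with a set $a/{\approx}$ in $V_n$. So its
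equality is $n$-small, and quantification over it preserves $n$-smallness.

\begin{lemma}\label{lem:coded}
Every element of $V_n$ is an $n$-coded set. The $n$-coded sets are closed under
dependent sums, dependent products, and separation by $n$-small statements. The
set of $n$-small subsets of $W$ is $(n+1)$-coded. In each case the codes are
given by formulas that do not mention $n$.
\end{lemma}

\begin{proof}
Code $x\in V$ by $\check x=\cd{\{\check y\mid y\in x\}}$. This is injective by
induction. Code a pair whose components have codes $w,w'$ by
$\cd{\{\cd{\{w\}},\cd{\{w,w'\}}\}}$. Code a function by $\cd{G}$, where $G$ is
the set of codes of the pairs in its graph, and code a small subset $X$ by
$\cd{X}$.

Except for products, smallness of the images is immediate from the closure
properties above and from $V_n\in V_{n+1}$. For $\prod_{b\in B}C_b$, the union
$Y$ of the sets of codes of the $C_b$ is $n$-small. So $Y^B$ is in bijection
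with an element of $V_n$, and the product is cut out of it by an $n$-small
statement. Each graph is $n$-small, so the codes lie in $W_n$, and therefore they
form an $n$-small subset.
\end{proof}

\subsection{Realignment}

Put $\infty=\cd{1;\emptyset}$. An element of $W$ is \emph{$n$-padded} if it is
$\cd{Z}$ for an $n$-small $Z$ with $\infty\in Z$. For such an element $w$ we
write $Z(w)$ for this unique $Z$. An \emph{$n$-set} is an $n$-small subset of $W$
whose elements are $n$-padded. It is $n$-coded by its inclusion in $W$.

Let $p\in V_n$ be a truth value, let $b\in W_n$, and let $w$ be an $n$-padded
element given under the assumption $p$. Formally, $w$ is a function with domain
$p$. We define the $n$-padded element
\[
\ext(p,w,b)=\cd{Z},\qquad\text{where}\quad
Z=\bigl\{\infty,\ \cd{p;\{b\}}\bigr\}\cup\bigcup_{z\in p}Z(w(z)).
\]

\begin{lemma}\label{lem:ext}
If $p$ holds, then $\ext(p,w,b)=w$. If $\ext(p,w,b)=\ext(p',w',b')$, then $p$
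holds, or $p'$ holds, or $b=b'$.
\end{lemma}

\begin{proof}
If $p$ holds, then $\cd{p;\{b\}}=\infty\in Z(w)$ by~\eqref{eq:flag}, so
$Z=Z(w)$. For the second claim, $\cd{p;\{b\}}$ belongs to the set $Z'$ formed
from $(p',w',b')$. If it is $\infty$, then $p$ holds. If it is
$\cd{p';\{b'\}}$, then $p$ holds or $b=b'$. If it lies in the union indexed by
$p'$, then $p'$ holds.
\end{proof}

\begin{theorem}[Realignment]\label{thm:realign}
Let $B$ be an $n$-coded set and $p\in V_n$ a truth value. Assume that, under the
assumption $p$, we are given an $n$-set $A$ and a bijection $\theta:B\to A$. Then
we can define an $n$-set $A'$ and a bijection $\theta':B\to A'$ such that $A'=A$
and $\theta'=\theta$ if $p$ holds.
\end{theorem}

\begin{proof}
Put $\theta'(b)=\ext(p,\theta(b),c(b))$ and let $A'$ be the image of $\theta'$.
This is an $n$-set, and the two equations follow from Lemma~\ref{lem:ext}. If
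$\theta'(b)=\theta'(b')$, the same lemma shows that $c(b)=c(b')$ or that $p$
holds. In the second case $\theta(b)=\theta(b')$. In both cases $b=b'$.
\end{proof}

\section{Semantics}\label{sec:semantics}

We now turn to cubical sets, that is, presheaves on the De~Morgan cube category
of \cite[Section~8.1]{CCHM}. This category belongs to $V_0$. As
in~\cite{OP}, we mostly argue in the internal extensional type theory of
presheaves, where ``on $\varphi$'' means ``under the assumption $\varphi$''. From
now on the level $n$ of a family is at least $1$.

\subsection{Families and cofibrations}

A proposition over $\Gamma$ is a subpresheaf $P\subseteq\Gamma$. It is
\emph{$m$-small} if every statement $\rho\in P(I)$ is $m$-small. A
\emph{cofibration} is a $0$-small proposition. Cofibrations are classified by the
cubical set $\Phi$, where $\Phi(I)\in V_1$ is the set of those sieves on $I$ that
belong to $V_0$. They are closed under $\wedge$, $\vee$ and $\forall i:\II$. Every
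face formula gives a cofibration, compatibly with these three operations.

A \emph{family} $A$ over $\Gamma$ is a presheaf on the category of elements of
$\Gamma$. It is \emph{$n$-coded} if each set $A\rho$ is $n$-coded. No relation
between codes and restriction maps is required. It is an \emph{$n$-family} if
each $A\rho$ is an $n$-set.

By Lemma~\ref{lem:coded}, the $n$-coded families include $\II$, $\Phi$ and the
constant presheaf $\mathbb{N}$. They are closed under the dependent sums and
products of \cite[Section~8.2]{CCHM} and under separation by $n$-small
propositions, hence also under path types. These operations, with their codes,
commute strictly with substitution.

\begin{corollary}\label{cor:realign}
Let $B$ be an $n$-coded family over $\Gamma$, let $P\subseteq\Gamma$ be
$n$-small, and let $\theta$ be an isomorphism over $P$ from $B$ to an $n$-family
$A$ over $P$. Then $A$ and $\theta$ extend to an $n$-family over $\Gamma$ and an
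isomorphism of $B$ with it. The construction commutes with substitution and does
not depend on $n$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:realign} to each $B\rho$, with $p$ the truth value of
$\rho\in P(I)$, and transfer the restriction maps along the resulting
bijections. Over $P$ this gives the restriction maps of $A$, because $\theta$ is
natural.
\end{proof}

Taking $P$ empty, we can replace any $n$-coded family by an isomorphic
$n$-family. We do so tacitly for sums, products, path types and closed types.

\subsection{Regular composition}

Let $A$ be a family over $\Gamma$. An \emph{open box} in $A$ consists of a line
$\gamma:\II\to\Gamma$, a cofibration $\psi$, a line $u:(i:\II)\to A(\gamma\,i)$
given on $\psi$, and a base $a:A(\gamma\,0)$ equal to $u\,0$ on $\psi$. The box
is \emph{constant} if $\gamma$ is constant and, on $\psi$, we have $u\,i=a$ for
all $i$.

\begin{definition}
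A \emph{composition} for $A$ assigns to each open box an element
\[
\comp^i~A(\gamma\,i)~[\psi\mapsto u\,i]~a:A(\gamma\,1)
\]
which is $u\,1$ on $\psi$. It is \emph{regular} if it sends every constant box to
its base. A \emph{regular $n$-type} is an $n$-family with a regular composition.
\end{definition}

Regular types are stable under substitution. We write $A_i$ for $A(\gamma\,i)$,
and $\transp$ for composition with $\psi$ false. The filler of a box is the line
\[
\Fill~A~[\psi\mapsto u]~a
=\lambda i.\ \comp^k~A_{i\wedge k}~
[\psi\mapsto u\,(i\wedge k),\ (i=0)\mapsto a]~a
\]
from the base to the composite. It agrees with $u$ on $\psi$. In a regular type,
the filler of a constant box is a constant line.

\begin{lemma}\label{lem:regular}
Regular $n$-types contain $\NN$ and are closed under sums, products and path
types, with the compositions of \cite[Section~4.5]{CCHM}.
\end{lemma}

\begin{proof}
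Lines in $\NN$ are constant, so composition can return the base. In the other
cases the composite of a box with sides $u$ and base $a$ is
\[
\begin{array}{ll}
\bigl(v\,1,\ \comp^i~B_i(v\,i)~[\psi\mapsto(u\,i).2]~a.2\bigr)
 &\text{for }(x:A)\times B,\\[2pt]
\lambda x.\ \comp^i~B_i(w\,i)~[\psi\mapsto u\,i\,(w\,i)]~(a\,(w\,0))
 &\text{for }(x:A)\to B,\\[2pt]
\lambda j.\ \comp^i~A_i~[\psi\mapsto u\,i\,j,\ (j=0)\mapsto x_i,\
 (j=1)\mapsto y_i]~(a\,j)
 &\text{for }\Path~A~x~y.
\end{array}
\]
Here $v$ is the filler of the first components, and $w$ is the line ending at $x$
obtained by filling backwards with no sides. If the given box is constant, then
so are $v$ and $w$. Each displayed box is then constant, and the result is $a$.
\end{proof}

Dependent path types are treated by the same formula as path types.

\subsection{Division}

Types in the universe will carry one more operation.

\begin{definition}
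A \emph{division} on a family $A$ assigns to two lines $p,q:\II\to A\,x$ in the
same fiber, with $p\,0=q\,0$, a path $p\dv q$ from $p\,1$ to $q\,1$, in such a way
that $p\dv p$ is constant. A \emph{divided $n$-type} is a regular $n$-type with a
division.
\end{definition}

The condition is read internally. So $p\dv q$ is constant on any proposition on
which $p=q$, whether or not this proposition is a cofibration.

\begin{lemma}\label{lem:square}
Let $A$ be a divided type, and let $v,v'$ be lines over $\gamma$ with
$v\,0=v'\,0$.
\begin{enumerate}
\item There is a path $\kappa(v,v')$ in $A_1$ from $v\,1$ to $v'\,1$. It is
constant if $v=v'$, and it equals $v\dv v'$ if $\gamma$ is constant.
\item There is a square $s=\sq(v,v')$, with $s(i,j):A_i$, such that
\[
s(i,0)=v\,i,\quad s(i,1)=v'\,i,\quad s(0,j)=v\,0,\quad
s(1,j)=\kappa(v,v')\,j.
\]
It does not depend on $j$ if $v=v'$.
\end{enumerate}
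\end{lemma}

\begin{proof}
Put $\bar v\,i=\transp^k~A_{i\vee k}~(v\,i)$, a line in $A_1$. By regularity
$\bar v\,1=v\,1$, and $\bar v=v$ if $\gamma$ is constant. Since
$\bar v\,0=\bar v'\,0$, we can take $\kappa(v,v')=\bar v\dv\bar v'$. For the
square take
\[
s(i,j)=\kappa\bigl(\lambda k.\,v\,(i\wedge k),\
\lambda k.\,v'\,(i\wedge k)\bigr)\,j.
\]
At $i=0$ the two arguments of $\kappa$ are equal, which gives $s(0,j)=v\,0$.
\end{proof}

\begin{lemma}\label{lem:divided}
Divided $n$-types contain $\NN$ and are closed under sums, products and path
types.
\end{lemma}

\begin{proof}
For $\NN$ take the constant path. For products and path types divide pointwise.
In a path type this respects the two endpoints, since at each endpoint the two
lines to be divided are equal.

For sums, let $(p,p')$ and $(q,q')$ be lines with the same origin. Put
$s=\sq(p,q)$, and let $t(i,-)$ be the filler in $B(s(i,-))$ with base $p'\,i$ and
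no sides. By regularity $t(0,j)=p'\,0$. So $t(-,1)$ and $q'$ are lines over $q$
with the same origin, and we take the path
\[
\lambda j.\ \Bigl(s(1,j),\ \comp^m~B(s(1,j))~
[(j=1)\mapsto\kappa(t(-,1),q')\,m]~t(1,j)\Bigr).
\]
It ends at $(q\,1,q'\,1)$, and by regularity it starts at $(p\,1,p'\,1)$. If the
two given lines are equal, then $s(i,j)=p\,i$ and $t(i,j)=p'\,i$. The displayed
box is then constant, and the path is constant.
\end{proof}

\begin{lemma}\label{lem:smalleq}
A regular type whose equality is a cofibration has a division.
\end{lemma}

\begin{proof}
The proposition $(p=q)$ is $\forall i.\,p\,i=q\,i$, hence a cofibration. Put
\[
(p\dv q)\,j=\comp^i~(A\,x)~
[(j=0)\vee(p=q)\mapsto p\,i,\ (j=1)\mapsto q\,i]~(p\,0).\qedhere
\]
\end{proof}

\section{Glueing}\label{sec:glue}

In this section we give two compositions for glueing. The first is the one
of~\cite{CCHM}, and will interpret $\Glue$. The second differs from it in one
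step, and will be used for the universe.

\subsection{Semantic glueing}

Let $A$ be a regular $n$-type over $\Gamma$ and let $\varphi\subseteq\Gamma$ be a
cofibration. Over $\varphi$, let $T$ be a regular $n$-type and let
$e:\Equiv~T~A$, with underlying function $f$. Thus $e$ gives, for $y:A$, a center
$z_y$ of the fiber
\[
F(y)=(t:T)\times\Path~A~y~(f\,t)
\]
and a path $h_y\,w$ from $z_y$ to each $w:F(y)$. For the identity equivalence
$\ident_A$ of \cite[Section~6.1]{CCHM} we have $z_y=(y,1_y)$ and
$h_y\,(t,\beta)\,i=(\beta\,i,\lambda j.\,\beta\,(i\wedge j))$. In that case
$h_y\,z_y$ is constant.

Let $G$ be the $n$-coded family of pairs $(t,a)$, where $a:A$, and $t:T$ is given
on $\varphi$ with $f\,t=a$. Over $\varphi$ the first projection is an isomorphism
$G\cong T$.

\begin{theorem}\label{thm:glue}
The composition of \cite[Section~6.2]{CCHM} on $G$ is regular, and over
$\varphi$ the first projection preserves it.

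If $A$ and $T$ are divided, then $G$ also has a division and a second regular
composition, with the following properties.
\begin{enumerate}
\item Over $\varphi$ the first projection preserves both.
\item Let $P\subseteq\Gamma$ be any proposition such that, over $P\cap\varphi$,
we have $T=A$ as divided types and $e=\ident_A$. Then over $P$ the second
projection is an isomorphism $G\cong A$, and it preserves both.
\end{enumerate}
\end{theorem}

The second projection is invertible over $P$ because there $t=a$ on $\varphi$.
The rest of the proof occupies the next two subsections.

\subsection{Composition for glueing}

Take an open box in $G$ over $\gamma$, with sides $(t,a)$ on $\psi$ and base
$(t_0,a_0)$. A subscript $i$ on $\varphi$, $A$, $T$, $f$ or $F$ denotes its value
at $\gamma\,i$. Put $\delta=\forall i.\,\varphi_i$ and
\[
\tilde a=\Fill~A~[\psi\mapsto a]~a_0,\qquad y=\tilde a\,1,\qquad
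\tilde t=\Fill~T~[\psi\mapsto t]~t_0\quad(\text{on }\delta).
\]
On $\delta$ we need a path $\omega$ from $y$ to $f_1(\tilde t\,1)$ that is
constant on $\psi$. The two compositions correspond to the two choices
\begin{align}
\omega&=\lambda j.\ \comp^i~A_i~[\psi\vee(j=1)\mapsto f_i(\tilde t\,i)]~a_0,
 \label{eq:pres}\\
\omega&=\kappa\bigl(\tilde a,\ \lambda i.\,f_i(\tilde t\,i)\bigr).
 \label{eq:newpres}
\end{align}
The first is the operation $\mathsf{pres}$ of~\cite{CCHM}. The second is constant
on $\psi$ because there both arguments are the line $a$. With $z_y$ and $h_y$
taken at $\gamma\,1$, we continue as in~\cite{CCHM}:
\begin{align}
(t_1,\alpha)&=\comp^j~F_1(y)~
 [\delta\mapsto h_y\,(\tilde t\,1,\omega)\,j,\
  \psi\mapsto h_y\,(t\,1,1_y)\,j]~z_y
 \quad(\text{on }\varphi_1),\label{eq:fiber}\\
a_1&=\comp^j~A_1~[\varphi_1\mapsto\alpha\,j,\ \psi\mapsto y]~y.\label{eq:last}
\end{align}
The sides of~\eqref{eq:fiber} agree on $\delta\wedge\psi$, where $\tilde t=t$ and
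$\omega=1_y$. Hence $(t_1,\alpha)$ is $(\tilde t\,1,\omega)$ on $\delta$ and
$(t\,1,1_y)$ on $\varphi_1\wedge\psi$. So the sides of~\eqref{eq:last} agree as
well. We get $a_1=f_1\,t_1$ on $\varphi_1$ and $a_1=y=a\,1$ on $\psi$. Thus
$(t_1,a_1)$ is a composite in $G$. If $\gamma$ lies in $\varphi$, then $\delta$
holds and $t_1=\tilde t\,1$ is the composite in $T$.

Assume that the box is constant. Then $\delta=\varphi_1$, and $\tilde a$ and
$\tilde t$ are constant. The path~\eqref{eq:pres} is constant by regularity, and
the path~\eqref{eq:newpres} is constant because its arguments are equal. So
$(t_1,\alpha)=(t_0,1_{a_0})$ on $\varphi_1$. The box in~\eqref{eq:last} is then
constant, and $a_1=a_0$. Hence both compositions are regular.

Assume instead that $\gamma$ lies in $P$, and use~\eqref{eq:newpres}. On $\delta$
we have $\tilde t=\tilde a$, so $\omega$ is constant. Both elements to which
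$h_y$ is applied in~\eqref{eq:fiber} are therefore $z_y=(y,1_y)$. As $h_y\,z_y$ is
constant, regularity gives $(t_1,\alpha)=(y,1_y)$ on all of $\varphi_1$. The box
in~\eqref{eq:last} is again constant. So $a_1=y$, which is the composite in $A$.

\subsection{Division for glueing}

Let $(p',p)$ and $(q',q)$ be lines in one fiber of $G$ with the same origin. For
$j:\II$ define
\[
v_j\,i=\sq(p,q)(i,j),\qquad
w_j\,i=f\,(\sq(p',q')(i,j))\quad(\text{on }\varphi).
\]
Both are lines in $A$ starting at $p\,0$. We take the path
\[
\lambda j.\ \Bigl((p'\dv q')\,j,\
\comp^m~A~[\varphi\mapsto(v_j\dv w_j)\,m]~(v_j\,1)\Bigr).
\]
On $\varphi$ its second component is $w_j\,1=f\,((p'\dv q')\,j)$, so the path
lies in $G$. Its first component is the division of $T$.

Whenever $v_j=w_j$ on $\varphi$, the box is constant and the second component is
$v_j\,1=(p\dv q)\,j$. This happens at $j=0$ and $j=1$, so the endpoints are
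correct. It happens when the two given lines are equal, so we have a division.
It also happens over $P$, so there the second projection preserves division.
This proves Theorem~\ref{thm:glue}.

\medskip

We define $\Glue~[\varphi\mapsto(T,e)]~A$ by applying
Corollary~\ref{cor:realign} to $G$ and its first projection over $\varphi$. We
give it the \emph{first} composition, and the division above if $A$ and $T$ are
divided. Over $\varphi$ it is equal to $T$, with all its structure. The terms
$\glue$ and $\ugl$ are pairing and the second projection, transferred along the
isomorphism with $G$. They satisfy the rules of \cite[Section~6.1]{CCHM}.

\section{Universes and the univalence axiom}\label{sec:universe}

We now show that the universe of divided types has a regular composition, and
assemble the two models.

\subsection{Semantic universes}

Following Hofmann and Streicher~\cite{HS}, let $\UU_n(I)$ be the set of divided
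$n$-types over the representable cubical set $\yo I$, with restriction given by
substitution.

\begin{lemma}\label{lem:classify}
Maps $\Gamma\to\UU_n$ correspond bijectively, and naturally in $\Gamma$, to
divided $n$-types over $\Gamma$. The cubical set $\UU_n$ is $(n+1)$-coded, and
its equality is $n$-small.
\end{lemma}

\begin{proof}
A type over $\Gamma$ gives the map that sends $\rho\in\Gamma(I)$ to its
substitution along $\rho:\yo I\to\Gamma$. Conversely, let $X:\Gamma\to\UU_n$. We
take the fiber and the division at $\rho$ to be those of $X\rho$ at the identity
of $I$. A line in $\Gamma$ at stage $I$ is an element $\rho\in\Gamma(I,i)$, and we
compose over it as $X\rho$ composes over the identity of $I,i$. Naturality of $X$
makes these operations natural, and the two constructions are mutually inverse.

It remains to see that this composition is regular. A constant line has the form
$\rho=\rho's_i$, with $s_i:I,i\to I$ the degeneracy. Then
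$X\rho=(X\rho')s_i$. So we compose as $X\rho'$ does over the constant line $s_i$
of $\yo I$, and $X\rho'$ is regular.

An element of $\UU_n(I)$ consists of a $V_0$-indexed family of $n$-sets, together
with restriction, composition and division maps. Since $\Phi$ is $1$-coded, the
arguments and values of these maps range over $n$-coded sets. So $\UU_n(I)$ is
$(n+1)$-coded by Lemma~\ref{lem:coded}. Two elements are equal when their
$n$-sets are included in each other and their maps agree at all arguments. This
is an $n$-small statement.
\end{proof}

We can therefore treat an internal element of $\UU_n$ as a divided type, and
regularity applies to any constant line in $\UU_n$. The first part of the proof
works equally for regular types without division. It follows that types of
either kind, given compatibly on two subpresheaves, extend uniquely to their
union.

\subsection{Composition for the universe}

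\begin{theorem}\label{thm:universe}
The cubical set $\UU_n$ has a regular composition.
\end{theorem}

\begin{proof}
Let $\Delta$ be the cubical set of open boxes in $\UU_n$. Its elements are the
triples $(\varphi,E,A)$ with $\varphi:\Phi$ and $A:\UU_n$, where $E:\II\to\UU_n$
is given on $\varphi$ and $E\,0=A$. Let $P\subseteq\Delta$ be the subpresheaf of
constant boxes. It is $n$-small by Lemma~\ref{lem:classify}.

Over $\Delta$ we have the divided type $A$. Over $\varphi\subseteq\Delta$ we have
the divided type $T=E\,1$ and the equivalence
\[
e=\transp^k~\bigl(\Equiv~T~(E\,(1-k))\bigr)~\ident_T\ :\ \Equiv~T~A.
\]
This is transport in the regular type $\Equiv$ over $\UU_n\times\UU_n$. Over
$P\cap\varphi$ it is taken along a constant line, so there $T=A$ and
$e=\ident_A$.

Form the family $G$ of Section~\ref{sec:glue}, with its division and its
\emph{second} composition. By Theorem~\ref{thm:glue} we have isomorphisms
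$G\cong T$ over $\varphi$ and $G\cong A$ over $P$, both of which preserve this
structure. They agree over $P\cap\varphi$, where $t=a$. So they define an
isomorphism from $G$ to an $n$-family over the $n$-small proposition
$P\cup\varphi$. Extend it by Corollary~\ref{cor:realign}, and transfer the
structure of $G$ along the extension.

The result is a divided $n$-type over $\Delta$ that is equal to $E\,1$ over
$\varphi$ and to $A$ over $P$. Its classifying map $\Delta\to\UU_n$ is a regular
composition.
\end{proof}

\subsection{The two models}

\begin{proof}[Proof of Theorem~\ref{thm:main}, except for the spheres]
Contexts are cubical sets and terms are sections. Context extension, names,
restriction and systems are interpreted as in \cite[Section~8]{CCHM}. Systems of
types exist by the observation after Lemma~\ref{lem:classify}.

For the first model, the types over $\Gamma$ are the regular $2$-types. They are
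closed under the type formers by Lemma~\ref{lem:regular} and
Section~\ref{sec:glue}. Their compositions are given by the equations of the
theory and satisfy regularity. The universe is $\UU_1$, which is a regular
$2$-type by Lemma~\ref{lem:classify} and Theorem~\ref{thm:universe}. Its terms
are the divided $1$-types, and decoding forgets the division. By
Lemma~\ref{lem:divided} and Section~\ref{sec:glue} these terms are closed under
the type formers, and decoding commutes with them.

For the second model, a type over $\Gamma$ is a divided $n$-type for some $n$.
By~\eqref{res} and Lemma~\ref{lem:classify}, equality in $\UU_n$ is a
cofibration. Theorem~\ref{thm:universe} and Lemma~\ref{lem:smalleq} then make
$\UU_n$ a divided $(n+1)$-type, that is, an element of $\UU_{n+1}$. We have
$\UU_n\subseteq\UU_{n+1}$. These inclusions commute with the type formers, since
none of their constructions depends on $n$.

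All operations commute with substitution. The derivation of univalence in
\cite[Section~7.2]{CCHM} uses glueing and composition, but it does not
use~\eqref{eq:U}. It therefore applies to every universe of both models.
\end{proof}

\section{Higher inductive types: the spheres}\label{sec:spheres}

This section completes the proof of Theorem~\ref{thm:main}. As
in~\cite{CCHM,CHM}, composition in a sphere is a constructor $\hcomp$. It now has
to reduce on constant boxes, which is an undecidable condition. We handle this
with Lemma~\ref{lem:ext}.

\subsection{Formation and introduction}

Fix $k\geqslant1$. Let $M(I)$ be the set of families $(w_g)$ of $0$-padded
elements, indexed by all maps $g:J\to I$, with restriction by reindexing. The
cubical set $M$ is $1$-coded and its equality is $0$-small. Call the component at
the identity the \emph{head} of an element. A map $X\to M$ is uniquely determined
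by the heads of its values, and these can be chosen with no naturality condition.

The cubical set of \emph{constructor terms} is the disjoint union of a point $*$,
of $\II^k$, and of the cubical set of open boxes $(\psi,u,a)$ in $M$. The
\emph{arguments} of a box are $a$ and the values of $u$. The other terms have no
arguments. At each stage, a term consists of data from $V_0$ and families in
$W_0$ indexed by elements of $V_0$. So the formulas of Lemma~\ref{lem:coded}
assign to it, injectively, a code $c(t)\in W_0$.

Let $\base:M$ have constant head $\ext(\emptyset,\emptyset,c(*))$. We say that
\begin{itemize}
\item $r:\II^k$ \emph{reduces} to $\base$ if some coordinate of $r$ is $0$ or $1$;
\item $(\psi,u,a)$ \emph{reduces} to $u\,1$ if $\psi$ holds, and to $a$ if it is
a constant box.
\end{itemize}
The last two cases agree where both apply. Being reducible is a $0$-small
proposition. Define a map $\con$ from terms to $M$ by giving $\con\,t$ the head
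$\ext(p,w,c(t))$, where $p$ says that $t$ is reducible and $w$ is the head of its
reduct. Then $\con\,*=\base$. By Lemma~\ref{lem:ext}, $\con$ sends a reducible
term to its reduct, and
\begin{equation}\label{eq:noconf}
\con\,t=\con\,t'\quad\text{implies}\quad
t\text{ is reducible, or }t'\text{ is reducible, or }t=t'.
\end{equation}

For $d\in V_0$ define $S_d\subseteq M$ by recursion, as the image under $\con$ of
the terms with all arguments in $\bigcup_{d'\in d}S_{d'}$. Put
$\Sp^k=\bigcup_{d\in V_0}S_d$. By induction on $d$, each $S_d$ is a $1$-small
proposition, so $\Sp^k$ is $1$-coded. The arguments of a term are indexed by an
element of $V_0$, so collection shows that $\Sp^k$ is closed under $\con$. By
induction on $d$, it is the least subpresheaf with this property.

We put $\LOOP(r)=\con\,r$ and $\hcomp~[\psi\mapsto u]~a=\con\,(\psi,u,a)$. The
reductions say that $\LOOP$ has the right boundary and that $\hcomp$ is a regular
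composition. Lemma~\ref{lem:smalleq} gives a division. Hence $\Sp^k$ is an
element of $\UU_1$.

\subsection{Elimination}

Let $A$ be a regular type over $\Gamma\times\Sp^k$. We argue internally and omit
the variable in $\Gamma$. Let $b:A(\base)$ and $l\,r:A(\LOOP(r))$ be given, with
$l\,r=b$ on the boundary of $\II^k$. We need a section $g$ of $A$ with
\begin{gather*}
g\,\base=b,\qquad g\,(\LOOP(r))=l\,r,\\
g\,(\hcomp~[\psi\mapsto u]~a)
 =\comp^i~A(v\,i)~[\psi\mapsto g\,(u\,i)]~(g\,a),
\end{gather*}
where $v$ is the filler of $(\psi,u,a)$ in $\Sp^k$.

Read these equations as rules that generate a subpresheaf $R$ of the total space
of $A$. The premises of the third rule are $(a,a')\in R$ and, on $\psi$,
$(u\,i,u'\,i)\in R$, for any open box $(\psi,u',a')$ over $v$. The least closed
$R$ exists by the same recursion over $V_0$ as above. We claim that each $x$ has
exactly one $y$ with $(x,y)\in R$.

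We prove this first for $x=\base$, and then for all $x$ by induction. In both
cases $x=\con\,t$, and the claim holds for the arguments of $t$. The rule for $t$
then gives some $(x,y_0)\in R$. We show by induction on $R$ that $(x',y)\in R$
and $x'=x$ imply $y=y_0$. Let $t'$ be the term of the last rule, so that
$\con\,t'=\con\,t$. By~\eqref{eq:noconf} there are three cases.
\begin{enumerate}
\item If $t=t'$, the premises are unique by the claim for the arguments of $t$.
So $y=y_0$.
\item If $t$ is reducible, then $t\neq*$, and $x$ is $\base$ or an argument of
$t$. So the claim for $x$ is already known.
\item Let $t'$ be reducible. If $t'$ lies in $\II^k$, then $x=\base$ and $y=b$.
Also $y_0=b$, by definition if $t=*$ and otherwise by the claim for $\base$. If
$t'$ is a box whose cofibration holds, then $(x,y)$ is one of the premises, and
the inner induction hypothesis applies. If $t'$ is a constant box, then $v$ is
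constantly $x$ and, by the same hypothesis, every premise is $(x,y_0)$. So
$y=y_0$ by regularity of $A$.
\end{enumerate}
Thus $R$ is the graph of a section $g$ that satisfies the equations. By
induction on $\Sp^k$ it is the only such section, so its construction commutes
with substitution. This finishes the proof of Theorem~\ref{thm:main}.

\section{Related and future work}

Regular fibrations are also called normal. Awodey~\cite{Awodey} uses them to
interpret identity types by path types, and Gambino and Larrea~\cite{GL} obtain
models with sums, products and identity types, leaving univalent universes open.
Lemma~\ref{lem:regular} is thus known in substance. Among type theories with
regularity, XTT~\cite{XTT} has canonicity but no univalence, and the theory
underlying Arend~\cite{Arend} has univalence but no canonicity.

It is also known that path types become identity types if all monomorphisms are
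cofibrations (see the introduction of~\cite{Swan}, and~\cite{FvdB}).
Lemma~\ref{lem:smalleq} is a form of this idea. The constructive obstacle is the
strictness axiom of Orton and Pitts~\cite{OP}, also called realignment, which
they verify for levelwise decidable cofibrations. Gratzer, Shulman and
Sterling~\cite{GSS} obtain it for all monomorphisms in a Grothendieck topos, in a
classical meta-theory with choice. Corollary~\ref{cor:realign} gives it
constructively, for coded families of presheaves and all small monomorphisms.

The negative results of Swan~\cite{Swan} concern presheaf assemblies, and
universes that extend the standard ones. They do not apply here: $W$ is an exact
quotient, which assemblies do not provide, and we lift the collection of
$n$-sets in place of $V_n$. The algorithm in Section~\ref{sec:glue} is that
of~\cite{CCHM}, apart from step~\eqref{eq:newpres}. Section~\ref{sec:spheres} is
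close in spirit to Swan's W-types with reductions~\cite{SwanW}.

The second part of Theorem~\ref{thm:main} is constructive but not predicative.
Condition~\eqref{res} is used once, to give $\UU_n$ a division, and we have not
been able to remove it.

\begin{remark*}
A division on $\UU_1$ already has an impredicative consequence, so a predicative
hierarchy needs a different operation. By univalence and
Lemma~\ref{lem:divided}, the type of contractible types in $\UU_1$ would be
contractible and divided. Dividing the two paths from its center and transporting
gives maps $X\to Y$ that are identities when $X$ and $Y$ are equal in this type.
Fix a contractible $B$ with points $b_0\neq b_1$, for instance
$(x:\Sp^1)\times\Path~\Sp^1~\base~x$. For a truth value $q\in V_1$ take
$X=((q\vee\neg q)\to B)$ and $Y=(1\to B)$. We get $b\in B$ such that $q$ implies
$b=b_0$ and $\neg q$ implies $b=b_1$. Then $\neg\neg q$ is equivalent to
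$b\neq b_1$. So the $\neg\neg$-stable truth values of $V_1$ form an element of
$V_1$.
\end{remark*}

Our models assign a natural number to each closed term of type $\NN$, but we
make no claim of syntactic canonicity: after removing~\eqref{eq:U}, the syntax
has no general rule for composing in a composite of types. Three questions
remain open.
\begin{enumerate}
\item Is there a predicative model with a hierarchy of regular univalent
universes?
\item Can the second composition of Section~\ref{sec:glue} be made part of a
regular type theory with canonicity and decidable type checking?
\item Does Section~\ref{sec:spheres} extend to higher inductive types with
parameters, such as the propositional truncation of~\cite{CCHM}, which we have
not treated?
\end{enumerate}

\appendix

\section{Details of the obstruction}\label{app:collapse}

We prove Theorem~\ref{thm:collapse}. We work in the syntax, with regularity and
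equation~\eqref{eq:U}, and all displayed equations are judgmental. Composition
for $\Glue$ is computed by~\eqref{eq:pres}, \eqref{eq:fiber}
and~\eqref{eq:last}.

For composable paths $p$ and $q$ in a type $X$, put
\[
p\cdot q=\pabs{m}\comp^k~X~[(m=1)\mapsto q~k]~(p~m).
\]
By regularity this path starts at $p~0$, and $p\cdot1=p$. Path induction on $q$
shows that it is path equal to the usual concatenation. So $q\mapsto p\cdot q$ is
an equivalence.

\subparagraph*{Step 1}
We derive an equation for an arbitrary line of types. For $A:\U$ and a fresh name
$j$, regularity and~\eqref{eq:U} give
\[
A=\comp^k~\U~[(j=1)\mapsto A]~A=\Glue~[(j=1)\mapsto(A,\eq^k~A)]~A.
\]
The function underlying $\eq^k~A$ is transport along a constant line, hence the
identity. Thus $\ugl$ gives a map $u_A:A\to A$. It depends only on $A$ and $j$,
and it is the identity at $j=1$.

Let $L:\U$ be a line in the direction $i$ and let $b:L(i0)$, both independent of
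$j$. We compute $\transp^i~L~b$ by viewing $L$ as this $\Glue$ type. Then $\psi$
is false and $\delta=\varphi_1=(j=1)$, so $\alpha=\omega$. Applying $\ugl$ to the
result gives
\begin{equation}\label{eq:key}
u_{L(i1)}\,(\transp^i~L~b)
=\comp^m~L(i1)~[(j=1)\mapsto\omega~m]~\bigl(\transp^i~L~(u_{L(i0)}\,b)\bigr),
\end{equation}
where $\omega=\pabs{m}\comp^i~L~[(m=1)\mapsto\Fill^i~L~[]~b]~b$.

\subparagraph*{Step 2}
We choose a line for which only $\omega$ depends on a certain proof. Let $S:\U$
and $c:S$. Let $e:\Equiv~S~S$ be the identity function, with centers $(y,1_y)$
and \emph{arbitrary} contractions $h_y$ of the fibers. Define a loop at $c$, a
line and a base by
\[
\ell=\pabs{k}(h_c~(c,1_c)~k).1,\qquad
L=\Glue~[(i=1)\mapsto(S,e)]~S,\qquad b=\glue~[]~c.
\]
The endpoints $L(i0)=\Glue~[]~S$ and $L(i1)=S$ do not depend on $h$. We run the
algorithm three times. Each time $\delta$ is false.
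\begin{itemize}
\item For $\transp^i~L~b'$, regularity gives $y=\ugl~b'$ and
$(t_1,\alpha)=(y,1_y)$. As $\varphi_1$ is true, the result is $t_1=\ugl~b'$.
\item For $\Fill^i~L~[]~b=\comp^k~L(i/i\wedge k)~[(i=0)\mapsto b]~b$, we get
$y=c$ and $\varphi_1=(i=1)$. On $\varphi_1$ the box~\eqref{eq:fiber} has no
sides, so $(t_1,\alpha)=(c,1_c)$ and $a_1=c$. The filler is
$\glue~[(i=1)\mapsto c]~c$.
\item For $\omega~m$ we therefore get $y=c$, and~\eqref{eq:fiber} has the one
side $(m=1)\mapsto h_c~(c,1_c)$. The result is the first component
$\comp^k~S~[(m=1)\mapsto\ell~k]~c$. So $\omega=1_c\cdot\ell$.
\end{itemize}
Abstracting $j$ in~\eqref{eq:key}, we obtain
\begin{equation}\label{eq:indep}
q=p\cdot(1_c\cdot\ell),\qquad\text{where}\quad
p=\pabs{j}\ugl~(u_{L(i0)}\,b),\quad q=\pabs{j}u_S\,c.
\end{equation}
Neither $p$ nor $q$ depends on $h$.

\subparagraph*{Step 3}
We put a given $2$-loop into $h$. Let $X:\U$, $x:X$ and
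$s:\Path~(\Path~X~x~x)~1_x~1_x$. Take
\[
S=(z:X)\times\Path~X~x~z,\qquad c=(x,1_x).
\]
This type is contractible by the paths
$d_y=\pabs{i}(y.2~i,\pabs{l}y.2~(i\wedge l))$ from $c$ to $y$, and $d_c$ is
constant. For a fresh name $n$, define loops at $c$ and at any $y:S$ by
\[
\mu=\pabs{k}\bigl(s~n~k,\ \pabs{l}s~(n\wedge l)~k\bigr),\qquad
\mu_y=\transp^i~\bigl(\Path~S~(d_y~i)~(d_y~i)\bigr)~\mu.
\]
By regularity $\mu_c=\mu$. For $z:S$ and $\beta:\Path~S~y~z$, let
$\tau=\mu_y\cdot\beta$ and
\[
h_y\,(z,\beta)=\pabs{k}\Bigl(\tau~k,\ \pabs{l}\mathsf{contr}~
[(l=0)\vee(k=0)\mapsto y,\ (l=1)\mapsto\tau~k,\ (k=1)\mapsto\beta~l]\Bigr).
\]
Here $\mathsf{contr}$ extends partial elements of the contractible type $S$
\cite[Section~5.1]{CCHM}. This is a path from $(y,1_y)$ to $(z,\beta)$, as
Step~2 requires. For this choice $\ell=\mu_c\cdot1_c=\mu$.

\subparagraph*{Step 4}
The first projection $\pi:S\to X$ commutes with composition, and it sends $\mu$
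to $s~n$. So~\eqref{eq:indep} gives
\[
K\,(s~n)=\pi q,\qquad\text{where}\quad K\,r=\pi p\cdot(1_x\cdot r).
\]
The map $K$ is an equivalence, and neither $K$ nor $\pi q$ depends on $n$. Thus
$K$ sends the path $s$ to a constant path. As an equivalence induces an
equivalence on path types, $s$ is path equal to the constant path. Hence the
double loop space of $X$ is contractible at every point, and $X$ is a $1$-type
\cite[Theorem~7.2.9]{HoTT}.

\medskip

Finally, assume that the spheres are in $\U$. Then $\Sp^2$ is a $1$-type, so its
generating $2$-loop is trivial. By the elimination rule, every $2$-loop in $\U$
is the image of this generator under a map $\Sp^2\to\U$. So $\U$ is a $1$-type.
But a univalent universe that contains $\Sp^1$ is not a $1$-type
\cite[Corollary~6.4.3]{HoTT}. This proves Theorem~\ref{thm:collapse}.

\end{document}
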